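\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Com}{\mathbb C}
\newcommand{\pd}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sol}{\mathrm{sol}}

\begin{document}
\title[Multisolitons for KdV on the half-line]{Universal multisoliton approximation for the KdV equation on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to a universal boundary layer, a wave maker for the Korteweg--de Vries equation on the right half-line produces only solitons. If the solution starts from rest, then at every time, and beyond any distance $d$ from the boundary, it differs from an exact multisoliton profile $V$ by at most $C(d^{-1}\sqrt V+d^{-2})$. The constant is absolute: the boundary datum may be arbitrarily large and need not decay or stay bounded in time. In the region $x\gg t^{1/3}$ the error is smaller than any power. The same estimates hold after time $a^3$ for arbitrary smooth initial data supported in $[0,a]$. As consequences we obtain the bound $u\ge-Cx^{-2}$, with the optimal power, the failure of approximate controllability in any time, and a complete description of the waves that can be generated far from the boundary. The main difficulty is that no norm of the solution is available. We overcome it by a monotonicity formula for the Lax pair in which the potential does not appear, and by a deformation of the Marchenko kernel that removes the radiation one dyadic scale at a time.
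\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries (KdV) equation on a half-line is the basic model for long waves sent into a channel from one end. Its solvability is now well understood, but much less is known about the waves that the boundary creates.

We consider the initial-boundary-value problem (IBVP)
\begin{equation}\label{IBVP}
\begin{cases}
\pd_tu+\pd_x(\pd_x^2u+u^2)=0,&(x,t)\in\R^+\times(0,T),\\
u(x,0)=u_0(x),&x\in\R^+,\\
u(0,t)=f(t),&t\in(0,T),
\end{cases}
\end{equation}
with real data. The case $u_0=0$ is the wave-maker problem.

The well-posedness theory of \eqref{IBVP}, with or without a transport term $\pd_xu$, was developed by Bona and Winther \cite{BW}, Colliander and Kenig \cite{CK}, Bona, Sun and Zhang \cite{BSZ1,BSZ2}, Faminskii \cite{Fa} and Holmer \cite{Holmer}. In particular, smooth compatible data give global smooth solutions \cite{Fa}. Cavalcante \cite{Cav} recently proved local well-posedness in $H^{-3/4}(\R^+)\times H^{1/12}(\R^+)$ by continuing the linear solution to $x<0$ with a carefully chosen profile.

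These results do not describe the shape of the solution. Computations and formal asymptotics indicate that sustained forcing emits a train of solitons; see Chu, Xiang and Baransky \cite{CXB} and Marchant and Smyth \cite{MS}. A proof has to deal with a boundary that does not conserve the scattering data, and the unified transform of Fokas \cite{Fokas} involves the unknown traces $u_x(0,t)$ and $u_{xx}(0,t)$. The long-time behaviour of forced integrable IBVPs appears among the open problems of Bona and Fokas \cite{BF} and of Deift \cite{Deift}. The rigorous results in the literature that we know of assume decay of the boundary values \cite{Fokas}, small forcing and damping \cite{BSZ3}, or closeness to a soliton with $f=0$ \cite{CM}. For the related control problem on $\R^+$, see Rosier \cite{Rosier} for the linear equation and Capistrano-Filho and Gallego \cite{CG} for small data.

For the Cauchy problem on the line, inverse scattering gives the emergence of solitons from decaying data \cite{ES} and from steplike data \cite{Kh,EGKT}. Rybkin \cite{Ry} and Grudsky and Rybkin \cite{GR} constructed and studied solutions with very general behaviour at $-\infty$ by means of Hankel operators. The asymptotic estimates in these settings depend on the scattering data of the solution. Our estimates do not depend on the solution at all.

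\subsection{Main result}

A \emph{multisoliton profile} is a function
\begin{equation}\label{eq:multi}
V=6\,\pd_x^2\log\tau,\qquad
\tau(x)=\det\Big(\delta_{ij}+\frac{c_i}{\kappa_i+\kappa_j}e^{-(\kappa_i+\kappa_j)x}\Big)_{i,j=1}^n,
\end{equation}
with $n\ge0$, $0<\kappa_1<\dots<\kappa_n$ and $c_i>0$; for $n=0$ we set $V=0$. These are the time slices of the multisoliton solutions. By Cauchy's determinant formula, $\tau$ is a sum of real exponentials with positive coefficients, so $V\ge0$. A \emph{soliton gas} on an open interval is a locally uniform limit there of multisoliton profiles; compare \cite{Mar2,GGJM}.

\begin{definition}\label{def:sol}
Let $a\ge0$. A real function $u\in C^\infty([0,\infty)\times[0,T])$ is a \emph{regular solution at rest beyond $a$} if
\begin{enumerate}
\item[(a)] $\pd_x^ku\in C([0,T];L^2(\R^+))$ for every $k\ge0$;
\item[(b)] $\pd_tu+\pd_x(\pd_x^2u+u^2)=0$;
\item[(c)] $u(x,0)=0$ for $x\ge a$.
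\end{enumerate}
If $a=0$ we say that $u$ \emph{starts from rest}.
\end{definition}

No condition is imposed on $T$, on the size of $u_0$, or on $f=u(0,\cdot)$.

\begin{theorem}\label{thm:main}
For every integer $N\ge0$ there is a constant $C_N$, depending only on $N$, with the following property. Let $u$ be a regular solution at rest beyond $a$, let $t\in(0,T]$ satisfy $t\ge a^3$, and let $d>0$. Then there is a multisoliton profile $V$ such that, for all $x\ge d$,
\begin{align}
|u(x,t)-V(x)|&\le C_N\Big(1+\frac{d^3}{t}\Big)^{-N}\Big(\frac{\sqrt{V(x)}}{d}+\frac1{d^2}\Big),\label{eq:main1}\\
\Big|\int_x^\infty\big(u(y,t)-V(y)\big)\,dy\Big|&\le C_N\Big(1+\frac{d^3}{t}\Big)^{-N}\frac1d.\label{eq:main2}
\end{align}
\end{theorem}

Taking $d=t^{1/3+\ve}$ gives, as $t\to\infty$,
$$u(x,t)=V_t(x)+O(t^{-N})\big(1+\sqrt{V_t(x)}\big)\qquad\text{for }x\ge t^{1/3+\ve},$$
for every $N$, uniformly over all boundary data, whether constant, periodic or growing. Taking $N=0$ shows that, even for $x\le t^{1/3}$, the solution is a multisoliton up to a boundary layer whose size is controlled uniformly in time. By scaling, solutions of $u_t+(u^2)_x+\ve^2u_{xxx}=0$ starting from rest are multisolitons up to $O(\ve^N)(1+\sqrt V)$ on $x\ge d$, for fixed $t$ and $d$. The theorem also applies to solutions on the line that satisfy Definition \ref{def:sol} on $x\ge0$, whatever data or forcing are present on $x<0$.

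The profile $V$ depends on $t$ and $d$; we do not claim that one multisoliton solution works for all times. We treat neither initial data with unbounded support nor the equation with a transport term.

\begin{corollary}\label{cor:lower}
\begin{enumerate}
\item[(a)] Under the hypotheses of Theorem \ref{thm:main},
$$u(x,t)\ge-C_N'\,x^{-2}(1+x^3/t)^{-N}\qquad(x>0),$$
where $C_N'$ depends only on $N$.
\item[(b)] The power $x^{-2}$ is optimal: $-6x^{-2}$ is a locally uniform limit on $\R^+$ of states reached from rest.
\item[(c)] Let $U$ be a limit in $\mathcal D'(\R^+)$ of states $u_n(\cdot,t_n)$ as in Theorem \ref{thm:main}. Then $U$ is locally bounded and $U\ge-C_0'x^{-2}$. For every $d>0$, \eqref{eq:main1} with $N=0$ holds for $U$ almost everywhere on $(d,\infty)$, with a soliton gas $V$.
\end{enumerate}
\end{corollary}

Part (c) covers every solution obtained as a limit of regular ones, however rough its boundary datum. It also shows that \eqref{IBVP} with $u_0=0$ is not approximately controllable by $f$, even in $\mathcal D'$, on a bounded window, and with free final time. Indeed, an arbitrarily small trough cannot be approximated if it lies far enough from the boundary. This is a nonlinear effect: for the linear equation the states reached from rest are dense in $L^2(\R^+)$ (Remark \ref{rem:linear}). Far from the boundary we can say exactly what is reachable.

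\begin{theorem}\label{thm:far}
Let $I\subset\R$ be an open interval and $U\in\mathcal D'(I)$. The following are equivalent.
\begin{enumerate}
\item[(i)] There are regular solutions $u_n$ starting from rest, times $t_n>0$ and points $x_n\to+\infty$ such that $u_n(x_n+\cdot,t_n)\to U$ in $\mathcal D'(I)$.
\item[(ii)] $U$ is a soliton gas on $I$.
\end{enumerate}
In this case $U$ is nonnegative and real analytic, and the convergence in \textup{(i)} is locally uniform.
\end{theorem}

\subsection{Strategy and the obstruction at large amplitude}

On a half-line, the potential $q=-u/3$ is encoded by a Marchenko kernel $F$, which is the sum of a Fourier integral (radiation) and finitely many exponentials (solitons). We must show that deleting the radiation has little effect on $x\ge d$.

The usual argument is that the Weyl discs of $-\pd_x^2+q$ shrink exponentially with the distance, so that conditions at $x=0$ are forgotten. This cannot give a universal bound. Where $-q$ has size $B\gg|\la|$, the rate at the spectral parameter $\la$ can be as small as $|\ima\la|/\sqrt B$, and we have no bound on $B$.

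We therefore move the Weyl discs in space-time. For every solution $\Psi$ of the Lax pair, the quantity $W=-\ima(\overline\Psi\Psi_x)/\ima\la$ satisfies
\begin{equation}\label{eq:key}
(\pd_t+\pd_x^3)W=6|\Psi_x|^2+6\re\la\,|\Psi|^2 ,
\end{equation}
and $q$ does not appear. This gives contraction at a universal rate along lines of sufficiently large speed (Section \ref{sec:mono}). Since the required speed depends on $\la$, the solitons of different sizes are read off at different points of a broken line in the $(x,t)$-plane.

We then remove the radiation one dyadic scale at a time, from high to low energy (Section \ref{sec:chain}). Each intermediate kernel has no radiation above the current scale. This property alone bounds its Jost solutions pointwise, however many solitons it contains. The changes in the potential can then be summed (Section \ref{sec:proof}). Section \ref{sec:cons} contains the proofs of Corollary \ref{cor:lower} and Theorem \ref{thm:far}.

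\section{Notation and scattering theory on the half-line}\label{sec:not}

\subsection{The Lax pair and Jost solutions}
Let $u$ be a regular solution at rest beyond $a$, and put $q=-u/3$, so that $q_t+q_{xxx}-6qq_x=0$. If $a=0$, all derivatives of $q$ vanish at $t=0$, and we extend $q$ by zero to $t<0$. For each $\la\in\Com$ the system
\begin{equation}\label{eq:Lax}
\Psi_{xx}=(q-\la)\Psi,\qquad \Psi_t=(2q+4\la)\Psi_x-q_x\Psi
\end{equation}
is compatible and has a two-dimensional space of solutions. We always write $\la=-z^2$.

\begin{lemma}\label{lem:decay}
For all $\beta>0$ and $k\ge0$, $e^{\beta x}\pd_x^ku$ is bounded on $[0,\infty)\times[0,T]$.
\end{lemma}
\begin{proof}
We use Kato's weights \cite{Kato}. For $\rho=e^{\beta x}/(1+\ve e^{\beta x})$ with $0<\ve\le1$, we have $0\le\rho'\le\beta\rho$ and $|\rho'''|\le C_\beta\rho$. Moreover
$$\frac d{dt}\int_0^\infty\rho u^2\,dx=\int_0^\infty\big(-3\rho'u_x^2+\rho'''u^2+\tfrac43\rho'u^3\big)dx+B(t),$$
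where the boundary term $B$ is bounded uniformly in $\ve$. Since $u$ is bounded and $u_0$ has compact support, Gronwall's lemma bounds $\int e^{\beta x}u^2dx$ for every $\beta$. Interpolation on unit intervals with Definition \ref{def:sol}(a) gives the claim.
\end{proof}

Fix a reference time $t_*$. The Jost solution is $\psi(x,t,z)=e^{-zx+4z^3(t-t_*)}m(x,t,z)$, where
$$m(x,t,z)=1+\int_x^\infty\frac{1-e^{-2z(y-x)}}{2z}\,q(y,t)\,m(y,t,z)\,dy .$$
By Lemma \ref{lem:decay}, $\psi$ is entire in $z$, and $m-1$ and its derivatives decay faster than any exponential as $x\to\infty$. Also $m=1+O(|z|^{-1})$ uniformly for $\re z\ge0$. The function $\psi_t-(2q+4\la)\psi_x+q_x\psi$ solves the first equation in \eqref{eq:Lax} and decays faster than any exponential, so it vanishes. Hence $\psi$ and $\tilde\psi:=\psi(\cdot,\cdot,-z)$ solve \eqref{eq:Lax}, and $\psi\tilde\psi_x-\psi_x\tilde\psi=2z$.

For a point $P=(x,t)$ set
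\begin{equation}\label{eq:KR}
K(P,z)=\int_x^\infty|\psi(y,t,z)|^2dy\quad(\re z>0),\qquad R_P(z)=-\frac{\psi(P,-z)}{\psi(P,z)} .
\end{equation}
The function $R_P$ is meromorphic and $R_P(\bar z)=\overline{R_P(z)}$. It is unimodular, hence regular, on $i\R$. Its poles in $\re z>0$ are the finitely many $\kappa>0$ for which $-\kappa^2$ is a Dirichlet eigenvalue of $-\pd_y^2+q(y,t)$ on $(x,\infty)$; in particular $\kappa^2\le\sup|q|$. At such a point $\psi_x\tilde\psi=-2\kappa$ and $\psi_x\pd_z\psi=2\kappa K(P,\kappa)$. So the pole is simple, with residue
$$c_P(\kappa)=1/K(P,\kappa)>0 .$$

\subsection{The Marchenko transform}
A real function $F$ is an \emph{admissible kernel on $[x_0,\infty)$} if it is smooth on $[2x_0,\infty)$, rapidly decreasing with all its derivatives, and
$$\Q_F(g):=\|g\|_{L^2}^2+\iint F(y+y')g(y)\overline{g(y')}\,dy\,dy'>0\qquad\text{for }0\ne g\in L^2(x_0,\infty).$$
For $x\ge x_0$, let $H_x$ be the compact operator on $L^2(x,\infty)$ with kernel $F(y+y')$. Define
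\begin{gather*}
A(x,\cdot)=-(I+H_x)^{-1}F(x+\cdot),\qquad q_F(x)=-2\tfrac{d}{dx}A(x,x),\\
\psi_F(x,z)=e^{-zx}+\int_x^\infty A(x,y)e^{-zy}dy\qquad(\re z\ge0).
\end{gather*}
We use the following classical facts; see \cite[Chapters 3 and 4]{Mar1} and \cite{ZS,Poppe}.

\begin{enumerate}
\item[(M1)] The potential $q_F$ is smooth and rapidly decreasing, and $\psi_F''=(q_F+z^2)\psi_F$. As $z\to\infty$ in $\re z\ge0$,
$$-\psi_F'/\psi_F=z+q_F(x)/(2z)+O(|z|^{-2}).$$
\item[(M2)] If $F=\sum_{i=1}^nc_ie^{-\kappa_iy}$ is admissible, then $-3q_F$ is given by \eqref{eq:multi}.
\item[(M3)] If $F(\cdot,t)$ is a smooth family of admissible kernels with $F_t+8F_{yyy}=0$, then $-3q_F$ solves KdV.
\item[(M4)] Let $P=(b,t_*)$. Then $R_P(ik)+e^{2ikb}\in L^2(\R)$, and
$$F(y)=\frac1{2\pi}\int_\R\big(R_P(ik)+e^{2ikb}\big)e^{-iky}dk+\sum_\kappa c_P(\kappa)e^{-\kappa y}\qquad(y>2b)$$
is admissible on $[x_0,\infty)$ for every $x_0>b$, with $q_F=q(\cdot,t_*)$ and $\psi_F=\psi(\cdot,t_*,\cdot)$.
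\end{enumerate}

Write $G(z)=\int e^{-zy}g(y)\,dy$ for the Laplace transform of $g$, and
$$K_F(x,z,z')=\int_x^\infty\psi_F(y,z)\overline{\psi_F(y,z')}\,dy,\qquad K_F(x,z)=K_F(x,z,z).$$
The next two formulas are standard, and we recall their proofs.

\begin{lemma}\label{lem:var}
Let $x\ge x_0$.
\begin{enumerate}
\item[(a)] For finitely many $\alpha_i\in\Com$ and $z_i$ with $\re z_i>0$,
$$\sup_{0\ne g\in L^2(x,\infty)}\frac{|\sum_i\alpha_iG(z_i)|^2}{\Q_F(g)}=\sum_{i,j}\alpha_i\bar\alpha_jK_F(x,z_i,z_j).$$
\item[(b)] Let $\nu$ be a complex measure on a bounded subset of $\{\re z>0\}$ with $\int(\re z)^{-1}d|\nu|<\infty$. If the kernels $F_s=F+s\int e^{-zy}d\nu(z)$, $0\le s\le1$, are admissible, then
$$\pd_s\int_x^\infty q_{F_s}\,dy=-2\int\psi_{F_s}(x,z)^2\,d\nu,\qquad
\pd_sq_{F_s}(x)=4\int\psi_{F_s}\psi_{F_s}'(x,z)\,d\nu .$$
\end{enumerate}
\end{lemma}
\begin{proof}
For continuous $h\in L^2(x,\infty)$, the symmetry of $H_x$ gives
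\begin{equation}\label{eq:eval}
\big((I+H_x)^{-1}h\big)(x)=h(x)+\int_x^\infty A(x,y)h(y)\,dy .
\end{equation}
Let $e_z(y)=e^{-zy}$ and $\Theta(x,\cdot)=(I+H_x)^{-1}e_z$. Then $\Theta(x,x)=\psi_F(x,z)$. Differentiating the equation for $\Theta$ in $x$ gives $\pd_x\Theta=-\psi_F(x,z)A(x,\cdot)$. Therefore
$$\pd_x\langle(I+H_x)^{-1}e_z,e_{z'}\rangle=-\psi_F(x,z)\overline{\psi_F(x,z')},$$
so $\langle(I+H_x)^{-1}e_z,e_{z'}\rangle=K_F(x,z,z')$. Part (a) follows by duality.

For (b), differentiate the equation for $A$ in $s$ to get
$$(I+H_x)\pd_sA(x,\cdot)=-\int\psi_{F_s}(x,z)\,e_z\,d\nu .$$
By \eqref{eq:eval}, $\pd_sA(x,x)=-\int\psi_{F_s}^2d\nu$. Finally $\int_x^\infty q_{F_s}=2A(x,x)$.
\end{proof}

\section{A monotonicity formula without the potential}\label{sec:mono}

In this section $\re z>0$ and $\ima\la\ne0$. For a solution $\Psi$ of \eqref{eq:Lax} let
$$W=W[\Psi]=-\frac{\ima(\overline\Psi\,\Psi_x)}{\ima\la}.$$

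\begin{lemma}\label{lem:identity}
We have $W_x=|\Psi|^2$, and \eqref{eq:key} holds.
\end{lemma}
\begin{proof}
The first identity follows from $\Psi_{xx}=(q-\la)\Psi$. Put $\gamma=2q+4\la$. Then \eqref{eq:Lax} gives $\Psi_{xt}=q_x\Psi_x+(\gamma(q-\la)-q_{xx})\Psi$, so
$$\pd_t(\overline\Psi\Psi_x)=\bar\gamma\,|\Psi_x|^2+\big(\gamma(q-\la)-q_{xx}\big)|\Psi|^2 .$$
Since $\ima(\gamma(q-\la))=(2q-8\re\la)\ima\la$, we obtain
$$W_t=4|\Psi_x|^2+(8\re\la-2q)|\Psi|^2 .$$
On the other hand, $W_{xxx}=(|\Psi|^2)_{xx}=2|\Psi_x|^2+2(q-\re\la)|\Psi|^2$. Adding the two formulas gives \eqref{eq:key}.
\end{proof}

In particular $W[\psi](P)=-K(P,z)$. Define the \emph{Weyl disc}
$$D(P)=D(P,z)=\{r\in\Com:\ W[\tilde\psi+r\psi](P)\ge0\}.$$
As a Hermitian form in $(\Psi,\Psi_x)$, $W$ has determinant $-1/(2\ima\la)^2$. In the basis $(\psi,\tilde\psi)$ its determinant is therefore $-|z|^2/(\ima\la)^2$. Completing the square in $r$, we find that $D(P)$ is a closed disc and
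\begin{equation}\label{eq:diam}
\operatorname{diam}D(P)=\frac{2|z|}{|\ima\la|\,K(P,z)},\qquad R_P(z)\in D(P).
\end{equation}
The last assertion holds because $\tilde\psi+R_P\psi$ vanishes at $P$. Since $W_x\ge0$, the discs increase with $x$ at fixed time. The next result compares different times.

\begin{proposition}\label{prop:mono}
Let $w,\Delta>0$ and $v\in\R$. Let $P=(x_1,t_1)$ and $P'=(x_1+w+v\Delta,\,t_1+\Delta)$, where $x_1\ge0$, $x_1+v\Delta\ge0$, and $q$ is defined for $t_1\le t\le t_1+\Delta$. If
$$\mu:=6\re\la+v-9\pi^2w^{-2}\ge0,$$
then
$$D(P)\subset D(P'),\qquad K(P',z)\le e^{-2\sqrt\mu\,|\ima\la|\Delta}K(P,z).$$
\end{proposition}
\begin{proof}
Let $\varrho(y)=c\sin^3(\pi y/w)$ on $[0,w]$, with $c$ chosen so that $\phi=\varrho^2$ has integral one. From $(\sin^3)''=6\sin-9\sin^3$ and $(\sin^6)''=30\sin^4-36\sin^6$ we get
$$\phi''=5\varrho\varrho''+9\pi^2w^{-2}\phi .$$
For any smooth $h$ we have $0\le\int|(\varrho h)'|^2=\int\phi|h'|^2-\int\varrho\varrho''|h|^2$. Hence
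\begin{equation}\label{eq:Hardy}
\int_0^w\phi''|h|^2\le5\int_0^w\phi|h'|^2+9\pi^2w^{-2}\int_0^w\phi|h|^2 .
\end{equation}
Let $\Psi$ solve \eqref{eq:Lax} and set
$$\mathcal W(t)=\int_0^w\phi(y)\,W\big(x_1+y+v(t-t_1),t\big)\,dy .$$
By Lemma \ref{lem:identity}, two integrations by parts, and \eqref{eq:Hardy},
\begin{align*}
\mathcal W'&=\int\phi\big(6|\Psi_x|^2+(6\re\la+v)|\Psi|^2\big)-\int\phi''|\Psi|^2\\
&\ge\int\phi\big(|\Psi_x|^2+\mu|\Psi|^2\big)\ge2\sqrt\mu\int\phi|\Psi||\Psi_x|\ge2\sqrt\mu\,|\ima\la|\,|\mathcal W| .
\end{align*}
Since $W$ increases in $x$, we also have $W(P)\le\mathcal W(t_1)$ and $\mathcal W(t_1+\Delta)\le W(P')$. Thus $W(P)\ge0$ implies $W(P')\ge0$, which is the inclusion. For $\Psi=\psi$ we have $\mathcal W<0$, so $|\mathcal W|$ decays at the rate $2\sqrt\mu\,|\ima\la|$. This gives the bound on $K$.
\end{proof}

The initial condition enters the argument only through the following lemma and the analyticity of $\psi$ in $z$.

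\begin{lemma}\label{lem:zero}
We have $0\in D(x,t)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $a=0$ and $t\le0$;
\item[(ii)] $t\ge a^3/2$ and $x^2\re\la\ge64$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $q(\cdot,t)$ vanishes on $[x,\infty)$, then $\tilde\psi$ is a multiple of $e^{zx}$ there, and $W[\tilde\psi]=|\tilde\psi|^2/(2\re z)>0$. This proves (i), and shows that $0\in D(x_1,0)$ for $x_1\ge a$.

For (ii) we may assume $t>0$. Apply Proposition \ref{prop:mono} with
$$t_1=0,\quad\Delta=t,\quad w=x/2,\quad x_1=\max(a,x/2),\quad v=(x/2-x_1)/t,$$
so that $P'=(x,t)$. If $x\ge2a$, then $v=0$. Otherwise $|v|\le a/t\le2a^{-2}\le8x^{-2}$. In both cases $\mu\ge(384-8-36\pi^2)x^{-2}>0$.
\end{proof}

\begin{remark}
The discs are Weyl's, and the weighted integration in Proposition \ref{prop:mono} is in the spirit of Kato's local smoothing argument \cite{Kato}. Killip and Vi\c{s}an \cite{KV} obtain local smoothing in $H^{-1}(\R)$ from a related conservation law, built on the diagonal Green's function. The point here is that $q$ cancels in \eqref{eq:key}, so no norm of the solution enters.
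\end{remark}

\section{A chain of kernels ending at a multisoliton}\label{sec:chain}

\subsection{Kernels of finite level}
Let $E>0$. We say that $F$ has \emph{level $E$} if
$$F(y)=\frac1{2\pi}\int_\R r(k)e^{-iky}dk+\sum_{i=1}^nc_ie^{-\kappa_iy},\qquad c_i,\kappa_i>0,$$
where $r$ is smooth and supported in $\{k^2\le E\}$, with $r(-k)=\overline{r(k)}$ and $|r|\le1$. This class is convex and increases with $E$. By Plancherel's theorem,
\begin{equation}\label{eq:form}
\Q_F(g)=\frac1{2\pi}\int_\R\big(\alpha(k)+\beta(k)\big)dk+\sum_ic_i|G(\kappa_i)|^2,
\end{equation}
where
$$\alpha=\tfrac12\big(|G(ik)|^2+|G(-ik)|^2\big),\qquad\beta=\re\big(r(k)G(ik)\overline{G(-ik)}\big),\qquad|\beta|\le\alpha .$$
If $g\in L^2(x,\infty)$ and $\Q_F(g)=0$, then $G(ik)=0$ for $k^2>E$. Since $e^{zx}G$ belongs to the Hardy space of $\{\re z>0\}$, this forces $g=0$. So $F$ is admissible on every half-line.

\begin{lemma}\label{lem:Pick}
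Let $F$ have level $E$, let $\re z>0$, and let $\zeta=\sqrt{z^2+E}$ with $\re\zeta>0$. Then $q_F\le E$, the function $x\mapsto e^{2x\re\zeta}K_F(x,z)$ is nondecreasing, and
\begin{equation}\label{eq:Pick}
|\psi_F|^2\le2\re\zeta\,K_F(x,z),\qquad|\psi_F'+\zeta\psi_F|^2\le(E-q_F)\re\zeta\,K_F(x,z).
\end{equation}
\end{lemma}
\begin{proof}
Let $h>0$. The function $\zeta-z$ is bounded and holomorphic in $\re z>0$. By the Paley--Wiener theorem, if $g\in L^2(x,\infty)$, then $e^{-h\zeta}G$ is the Laplace transform of some $g_h\in L^2(x+h,\infty)$.

The multiplier $e^{-h\zeta}$ lies in $(0,1]$ at each $\kappa_i$. At $z=ik$ with $k^2\le E$, it is even in $k$ and lies in $(0,1]$. For $k^2>E$ it is unimodular, and there $r=0$. Hence \eqref{eq:form} gives $\Q_F(g_h)\le\Q_F(g)$. By Lemma \ref{lem:var}(a), the kernel
$$K_F(x+h,z,z')-e^{-h(\zeta+\bar\zeta')}K_F(x,z,z')$$
is positive semidefinite in $(z,z')$. Its diagonal gives the monotonicity. Dividing by $h$ and letting $h\to0$, we see that
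$$\mathcal M(z,z'):=(\zeta+\bar\zeta')K_F(x,z,z')-\psi_F(x,z)\overline{\psi_F(x,z')}$$
is positive semidefinite. Its diagonal gives the first bound in \eqref{eq:Pick}.

Fix $x$, and abbreviate $\psi(z)=\psi_F(x,z)$ and $p(z)=\psi_F'(x,z)+\zeta\psi_F(x,z)$. Green's formula and $z^2-\bar z'^2=\zeta^2-\bar\zeta'^2$ give
$$(\zeta-\bar\zeta')\,\mathcal M(z,z')=\psi(z)\overline{p(z')}-p(z)\overline{\psi(z')} .$$
Let $z'\to\infty$ along the ray $\arg z'=\pi/4$. By (M1), $p(z')/\psi(z')=(E-q_F)/(2\zeta')+O(|\zeta'|^{-2})$. Consequently
$$\frac{|\zeta'|^2\mathcal M(z',z')}{|\psi(z')|^2}\to\frac{E-q_F}2,\qquad
\frac{\bar\zeta'\,\mathcal M(z,z')}{\overline{\psi(z')}}\to p(z).$$
The first limit shows that $q_F\le E$. The inequality $|\mathcal M(z,z')|^2\le\mathcal M(z,z)\mathcal M(z',z')$ gives
$$|p(z)|^2\le\tfrac12(E-q_F)\mathcal M(z,z)\le(E-q_F)\re\zeta\,K_F(x,z).\qedhere$$
\end{proof}

\subsection{Derivation of the building blocks}
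For a point $P$ and a real $\theta\in C_c^\infty(\R)$, we localize the Dirichlet scattering data at $P$ by setting
$$F_P[\theta](y)=\frac1{2\pi}\int_\R\theta(k^2)R_P(ik)e^{-iky}dk+\sum_\kappa\theta(-\kappa^2)c_P(\kappa)e^{-\kappa y}.$$
Let $\tilde\theta\in C_c^\infty(\Com)$ extend $\theta$, with $|\bar\pd\tilde\theta(\la)|\le C|\ima\la|^2$. Apply Stokes' formula to $\tilde\theta(-z^2)R_P(z)e^{-zy}$ on the right half-plane, with small discs around the poles removed. The imaginary axis gives the integral in $F_P[\theta]$, and the circles give the sum. Thus
\begin{equation}\label{eq:Stokes}
F_P[\theta](y)=-\frac1\pi\iint_{\re z>0}\pd_{\bar z}\big[\tilde\theta(-z^2)\big]\,R_P(z)\,e^{-zy}\,dA(z),
\end{equation}
where $dA$ is area measure. We also allow $R_P$ to be replaced by $0$, in which case $F_P[\theta]=0$.

\begin{lemma}\label{lem:block}
Let $F^1,F^2$ be two such functions, with the same $\theta$ and with coefficients $R^1,R^2$. Suppose that $R^1(z),R^2(z)\in D(P',z)$ whenever $\la\in\operatorname{supp}\tilde\theta\setminus\R$. Then $F^1-F^2=\int e^{-zy}d\nu(z)$, where $\nu$ satisfies the hypotheses of Lemma \ref{lem:var}(b) and
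\begin{equation}\label{eq:block}
K(P',z)\,d|\nu|\le\frac{|\bar\pd\tilde\theta(\la)|}{\pi|\ima\la|}\,dA(\la).
\end{equation}
\end{lemma}
\begin{proof}
We have $|\pd_{\bar z}[\tilde\theta(-z^2)]|=2|z||\bar\pd\tilde\theta(\la)|$ and $dA(\la)=4|z|^2dA(z)$. So \eqref{eq:block} follows from \eqref{eq:Stokes} and \eqref{eq:diam}. The integrability of $(\re z)^{-1}$ follows from $\re z\ge|\ima\la|/(2|z|)$, because $1/K(P',z)$ is bounded on bounded subsets of $\{\re z>0\}$.
\end{proof}

\subsection{Definition}\label{sec:def}
Fix an integer $M\ge8$. Let $\chi\in C_c^\infty((-2,2))$ be even, equal to $1$ on $[-1,1]$, and nonincreasing on $[0,\infty)$. For $j\in\mathbb Z$ put $\chi_j(\la)=\chi(2^{-j}\la)$, and write
$$\chi_j-\chi_{j-1}=\theta_j^++\theta_j^-,\qquad\theta_j^\pm\ge0,\qquad\operatorname{supp}\theta_j^\pm\subset\pm[2^{j-1},2^{j+1}].$$
For $\theta=\chi_j$ or $\theta=\theta_j^+$ we use the almost analytic extension
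$$\tilde\theta(\xi+i\eta)=\chi(2^{1-j}\eta)\sum_{n=0}^M\theta^{(n)}(\xi)\frac{(i\eta)^n}{n!}.$$
It is supported where $\xi\in\operatorname{supp}\theta$ and $|\eta|\le2^j$. It satisfies $|\bar\pd\tilde\theta|\le C_M2^{-j}(2^{-j}|\eta|)^M$, and $\bar\pd\tilde\theta$ vanishes for $|\la|<2^{j-1}$. Hence, for $\gamma\ge0$,
\begin{equation}\label{eq:HS}
\iint\frac{|\bar\pd\tilde\theta(\la)|}{|\ima\la|}\,e^{-\gamma2^{-j}|\ima\la|}\,dA(\la)\le C_M\int_0^1s^{M-1}e^{-\gamma s}ds\le C_M(1+\gamma)^{-M}.
\end{equation}

Let $\ell_0=\ell_0(M)\ge10$ be a constant, to be fixed in Proposition \ref{prop:chain}(c). Let $\ell\ge\ell_0$ and $d=14\ell$. We work in one of two settings:
\begin{enumerate}
\item[(I)] $\ell=\ell_0$, and either $a=0$ or $t_*-\ell\ge a^3/2$;
\item[(II)] $a=0$ and $t_*=\ell/14$.
\end{enumerate}
For $j\ge0$ let
$$w_j=2^{-j/4}\ell,\qquad v_j=14\cdot2^j,\qquad\Delta_j=w_j/v_j,$$
and define $P_j=(x_j,t_j)$ by
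$$x_j=\ell+2\sum_{0\le i<j}w_i,\qquad t_j=t_*-\sum_{i\ge j}\Delta_i .$$
Then $P_j\to P_\infty=(b,t_*)$, where $b<d$, and $\ell/14<t_*-t_0<\ell$. In particular $t_0<0$ in setting (II).

If $\re\la\ge-2^{j+1}$, then $6\re\la+v_j-9\pi^2w_j^{-2}\ge2^j$. So Proposition \ref{prop:mono} applies to the pair $P_i,P_{i+1}$ for every $i\ge j$. Passing to the limit, we obtain, for $j\ge0$ and $\re\la\ge-2^{j+1}$,
\begin{equation}\label{eq:nested}
D(P_j)\subset D(P_{j+1})\subset D(P_\infty),\qquad K(P_\infty,z)\le e^{-\gamma_j2^{-j}|\ima\la|}K(P_j,z),
\end{equation}
where $\gamma_j=2^{j/4}\ell/7$.

Set $P_j=P_0$ for $j<0$. In setting (II), replace $R_{P_0}$ by $0$, so that $F_{P_0}[\theta]=0$. In both settings $R_{P_0}\in D(P_0)$, by \eqref{eq:diam} or by Lemma \ref{lem:zero}(i).

\begin{definition}\label{def:chain}
For $j\in\mathbb Z$ let
$$F_j=F_{P_j}[\chi_j]+\sum_{i>j}F_{P_i}[\theta_i^-].$$
\end{definition}

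The sum is finite, since all poles satisfy $\kappa^2\le\sup|q|$. Each $F_{P_i}[\theta_i^-]$ is a sum of exponentials with nonnegative coefficients, so $F_j$ has level $2^{j+1}$. For $j\le0$ the exponential part of $F_j$ does not depend on $j$. Calling it $F_\sol$, we have
\begin{equation}\label{eq:low}
F_j(y)=F_\sol(y)+\frac1{2\pi}\int_\R\chi_j(k^2)R_{P_0}(ik)e^{-iky}dk\qquad(j\le0).
\end{equation}
By (M2), $V=-3q_{F_\sol}$ is a multisoliton profile. It is the profile in Theorem \ref{thm:main}.

\subsection{Properties}
Let $F$ be the kernel of $q(\cdot,t_*)$ given by (M4) at $P_\infty$. For $j\le0$ put $y_j=2^{-j/2}d$.

\begin{proposition}\label{prop:chain}
The following hold if $\ell_0$ is large enough, depending only on $M$.
\begin{enumerate}
\item[(a)] \textup{(Increments)} $F_j-F_{j-1}=\int e^{-zy}d\nu_j(z)$, where $\nu_j$ is as in Lemma \ref{lem:var}(b) and is supported in $|z|^2\le2^{j+2}$. For $j\ge1$,
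$$\int K(P_\infty,z)\,d|\nu_j|\le C_M\ell^{-M}4^{-j}.$$
For $j\le0$, we have $\nu_j=0$ in setting \textup{(II)}, and in setting \textup{(I)}
$$\int K\big((y_j,t_*),z\big)\,d|\nu_j|\le C_M .$$
\item[(b)] \textup{(Convergence)} $\sup_{y\ge2d}y^2|F_j(y)-F(y)|\to0$ as $j\to+\infty$.
\item[(c)] \textup{(Coercivity)} $\Q_{F_j}\ge\frac14\Q_F$ on $L^2(d,\infty)$ for every $j\in\mathbb Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{(a)} Since $\chi_j-\theta_j^-=\chi_{j-1}+\theta_j^+$,
\begin{equation}\label{eq:incr}
F_j-F_{j-1}=F_{P_j}[\theta_j^+]+\big(F_{P_j}[\chi_{j-1}]-F_{P_{j-1}}[\chi_{j-1}]\big).
\end{equation}

Let $j\ge1$. On the support of $\tilde\theta_j^+$ we have $\re\la\ge1$, and $x_j\ge10$. By Lemma \ref{lem:zero} and \eqref{eq:diam}, both $0$ and $R_{P_j}$ lie in $D(P_j)$ there. On the support of $\tilde\chi_{j-1}$ we have $\re\la\ge-2^j$. By \eqref{eq:nested}, both $R_{P_{j-1}}$ and $R_{P_j}$ lie in $D(P_j)$ there. So Lemma \ref{lem:block} applies with $P'=P_j$ to both terms of \eqref{eq:incr}. The second part of \eqref{eq:nested} and \eqref{eq:HS} then give
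$$\int K(P_\infty,z)\,d|\nu_j|\le C_M\gamma_j^{-M}\le C_M\ell^{-M}4^{-j},$$
where we used $M\ge8$. The constant does not depend on $\ell_0$.

Let $j\le0$. The bracket in \eqref{eq:incr} vanishes, and in setting (II) so does the first term. In setting (I), on the support of $\tilde\theta_j^+$, we have
$$R_{P_0}\in D(P_0)\subset D(P_\infty)\subset D(y_j,t_*).$$
There we also have $y_j^2\re\la\ge d^2/2\ge64$, so $0\in D(y_j,t_*)$. Apply Lemma \ref{lem:block} with $P'=(y_j,t_*)$, and \eqref{eq:HS} with $\gamma=0$.

\emph{(b)} For large $j$ we have $F_j=F_{P_j}[\chi_j]$. We compare both $F$ and $F_j$ with $F_{P_\infty}[\chi_j]$.

By (M4), the distribution $S(y)=\frac1{2\pi}\int R_{P_\infty}(ik)e^{-iky}dk$ is the sum of $-\delta_{2b}$ and an $L^2$ function which is smooth and rapidly decreasing on $y>2b$. Inserting $\chi_j(k^2)$ convolves $S$ with a Schwartz approximate identity of width $2^{-j/2}$. Since $d>b$, it follows that $y^2(F_{P_\infty}[\chi_j]-F)\to0$ uniformly on $y\ge2d$.

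Next, by \eqref{eq:nested}, Lemma \ref{lem:block} applies to $F_{P_j}[\chi_j]-F_{P_\infty}[\chi_j]$ with $P'=P_\infty$. On the support of the resulting measure, $2^{j-1}\le|z|^2\le2^{j+2}$, and hence $\re z\ge\frac142^{-j/2}|\ima\la|$. Since $m=1+O(|z|^{-1})$, for large $j$ we also have
$$K(P_\infty,z)\ge\int_b^{(b+d)/2}|\psi(y,t_*,z)|^2dy\ge\tfrac18(d-b)\,e^{-(b+d)\re z}.$$
Using \eqref{eq:HS} with $\gamma=\frac142^{j/2}(y-b-d)$, we get
$$\big|F_{P_j}[\chi_j](y)-F_{P_\infty}[\chi_j](y)\big|\le C\big(2^{j/2}(y-b-d)\big)^{-M}\qquad(y\ge2d).$$
This proves (b).

\emph{(c)} Let $g\in L^2(d,\infty)$. By Lemma \ref{lem:var}(a), both $|G(z)|^2$ and $|G(\bar z)|^2$ are at most $K(P_\infty,z)\Q_F(g)$. So for $j\ge1$, part (a) gives
$$|\Q_{F_j}(g)-\Q_{F_{j-1}}(g)|=\Big|\int G(z)\overline{G(\bar z)}\,d\nu_j\Big|\le C_M\ell^{-M}4^{-j}\Q_F(g).$$
By (b), $\Q_{F_j}(g)\to\Q_F(g)$ as $j\to+\infty$. Fix $\ell_0$ so that $C_M\ell_0^{-M}\le1$. Summing the increments gives $\Q_{F_j}\ge\frac12\Q_F$ for all $j\ge0$.

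For $j<0$ we have $\chi_j=\chi_j\chi_0$. By \eqref{eq:low}, passing from $F_0$ to $F_j$ multiplies $\beta$ in \eqref{eq:form} by a factor $\vartheta(k)\in[0,1]$ and changes nothing else. Since $|\beta|\le\alpha$, we have $\alpha+\vartheta\beta\ge\frac12(\alpha+\beta)$. Thus $\Q_{F_j}\ge\frac12\Q_{F_0}\ge\frac14\Q_F$.
\end{proof}

\begin{remark}[Comparison with earlier constructions]
Lemma \ref{lem:Pick} is a form of the Herglotz property of reflectionless potentials due to Marchenko \cite{Mar2}; see also Hur, McBride and Remling \cite{HMR}. Marchenko kernels built from a Weyl function of the left half-line appear in \cite{Ry,GR}, where one Weyl function serves for all energies. Definition \ref{def:chain} uses a different one at each dyadic scale, and this is what makes the constants universal. Formula \eqref{eq:Stokes} is the Helffer--Sj\"ostrand device \cite{HS}, which is also the basis of $\bar\pd$ steepest descent \cite{MM}. Theorem \ref{thm:far} resembles Remling's theorem \cite{Rem} on reflectionless limits of Schr\"odinger potentials, with the KdV dynamics taking the place of a spectral hypothesis.
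\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\emph{Step 1: the normalized estimate.} In settings (I) and (II) we claim that, for $x\ge d=14\ell$,
\begin{equation}\label{eq:norm}
|u(x,t_*)-V(x)|\le C_M\ell^{-M}\big(1+\sqrt{V(x)}\big),\qquad
\Big|\int_x^\infty\big(u(y,t_*)-V(y)\big)dy\Big|\le C_M\ell^{-M}.
\end{equation}

For $j\in\mathbb Z$ and $0\le s\le1$, let $F_{j,s}=(1-s)F_{j-1}+sF_j$. This kernel has level $E=2^{j+1}$. Denote its potential, Jost solution and function $K$ by $q_{j,s}$, $\psi_{j,s}$ and $K_{j,s}$. By Proposition \ref{prop:chain}(c) and Lemma \ref{lem:var}(a),
\begin{equation}\label{eq:Kcomp}
K_{j,s}(x,z)\le4K\big((x,t_*),z\big)\le4K(P_\infty,z)\qquad(x\ge d).
\end{equation}
Set
$$\ve_j=\sup_{x\ge d,\ 0\le s\le1}\int K_{j,s}(x,z)\,d|\nu_j|(z).$$
For $j\ge1$, Proposition \ref{prop:chain}(a) gives $\ve_j\le C_M\ell^{-M}4^{-j}$. For $j\le0$ we have $\ve_j=0$ in setting (II).

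Let $j\le0$ in setting (I). On the support of $\nu_j$, $|\zeta|\le3\cdot2^{j/2}$, so $y_j\re\zeta\le3d$. We use the monotonicity in Lemma \ref{lem:Pick} if $x\le y_j$, and the fact that $K_{j,s}$ decreases in $x$ if $x\ge y_j$. With \eqref{eq:Kcomp} at the point $y_j\ge d$, this gives
$$K_{j,s}(x,z)\le e^{6d}K_{j,s}(y_j,z)\le4e^{6d}K\big((y_j,t_*),z\big)\qquad(x\ge d).$$
Here $d=14\ell_0$ depends only on $M$, so $\ve_j\le C_M$. In both settings we conclude that
\begin{equation}\label{eq:sum}
\Sigma:=\sum_{j\in\mathbb Z}\ve_j(2^j+2^{j/2})\le C_M\ell^{-M}.
\end{equation}

On the support of $\nu_j$, the bounds \eqref{eq:Pick} yield
$$|\psi_{j,s}|^2\le C2^{j/2}K_{j,s},\qquad|\psi_{j,s}\psi_{j,s}'|\le C\big(2^j+2^{j/2}|q_{j,s}|^{1/2}\big)K_{j,s}.$$
Put $Z_{j,s}=(1+q_{j,s}^2)^{1/4}$. By Lemma \ref{lem:var}(b), for $x\ge d$,
\begin{equation}\label{eq:ode}
\Big|\pd_s\int_x^\infty q_{j,s}\,dy\Big|\le C\ve_j2^{j/2},\qquad|\pd_sq_{j,s}(x)|\le C\ve_j(2^j+2^{j/2})Z_{j,s}(x).
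\end{equation}
The second bound implies $|\pd_sZ_{j,s}|\le C\ve_j(2^j+2^{j/2})$. So, for fixed $x$, $Z_{j,s}(x)$ varies by at most $C\Sigma$ along the whole chain. Returning to \eqref{eq:ode}, we see that $q_{F_j}$ converges locally uniformly on $[d,\infty)$ to limits $q_\pm$ as $j\to\pm\infty$, and
\begin{equation}\label{eq:pm}
|q_+-q_-|\le C\Sigma\big(1+\Sigma+|q_-|^{1/2}\big).
\end{equation}

It remains to identify the limits. Let $H_x^j$ be the operator associated with $F_j$. By \eqref{eq:eval},
\begin{equation}\label{eq:prim}
\frac12\int_x^\infty q_{F_j}\,dy=-F_j(2x)+\big\langle(I+H_x^j)^{-1}F_j(x+\cdot),F_j(x+\cdot)\big\rangle .
\end{equation}
For $x\ge d$ the inverses are bounded uniformly in $j$, by Proposition \ref{prop:chain}(c). As $j\to+\infty$, Proposition \ref{prop:chain}(b) gives $H^j_x\to H_x$ in norm, and $F_j(x+\cdot)\to F(x+\cdot)$ pointwise and in $L^2(x,\infty)$. As $j\to-\infty$, \eqref{eq:low} gives $F_j-F_\sol\to0$ uniformly and in $L^2(\R)$. In this case $H^j_x$ converges strongly to the operator of $F_\sol$, because $\chi_j(k^2)R_{P_0}(ik)\to0$ boundedly for $k\ne0$. The inverses then converge strongly as well.

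Thus \eqref{eq:prim} converges to the corresponding expressions for $F$ and $F_\sol$. It follows that $q_+=q(\cdot,t_*)$ and $q_-=-V/3$. Now \eqref{eq:norm} follows from \eqref{eq:sum}, \eqref{eq:pm} and the first bound in \eqref{eq:ode}.

\medskip\noindent\emph{Step 2: scaling.} Take $M=2N+8$, and let $u,a,t,d$ be as in the theorem. If $a>0$ and $d\ge2a$, it suffices to treat $u(a+\cdot,\cdot)$, which starts from rest, at the distance $d-a\in[d/2,d]$. So we may assume that $a=0$ or $d<2a$.

For $\ell\ge\ell_0$ let $\sigma=14\ell/d$, and consider
$$u^\sigma(x,t')=\sigma^{-2}u(x/\sigma,t'/\sigma^3),\qquad t_*=\sigma^3t .$$
This is a regular solution at rest beyond $\sigma a$, and $t_*\ge(\sigma a)^3$.

If $d^3/t\ge14^4\ell_0^2$, then $a=0$, because $d<2a$ would give $d^3/t<8$. Choose $\ell$ with $14^4\ell^2=d^3/t$. Then $t_*=\ell/14$, and $u^\sigma$ is in setting (II).

Otherwise choose $\ell=\ell_0$. If $a>0$, then $\sigma a>7\ell_0$, so $t_*-\ell_0\ge(\sigma a)^3/2$. Thus $u^\sigma$ is in setting (I).

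In both cases $1+d^3/t\le C_N\ell^2$. The class of multisoliton profiles is invariant under translation and under this scaling. Undoing the scaling in \eqref{eq:norm}, we get for $x\ge d$
$$|u(x,t)-V(x)|\le C_M\ell^{-M}\big(\sigma^2+\sigma\sqrt{V(x)}\big),\qquad
\Big|\int_x^\infty\big(u(y,t)-V(y)\big)dy\Big|\le C_M\ell^{-M}\sigma .$$
Since $\sigma=14\ell/d$ and $\ell^{2-M}\le\ell^{-2N}$, these bounds give \eqref{eq:main1} and \eqref{eq:main2}.\qed

\section{Proofs of Corollary \ref{cor:lower} and Theorem \ref{thm:far}}\label{sec:cons}

We need two facts about multisolitons. The first is a local variant of the Lundina--Marchenko compactness theorem; see \cite{Mar2}.

\begin{lemma}\label{lem:compact}
A sequence of multisoliton profiles that is bounded in $L^1_{\rm loc}(I)$ has a subsequence converging locally uniformly on $I$ to a nonnegative real analytic function.
\end{lemma}
\begin{proof}
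Let $[x-h,x+h]\subset I$ and let $V=6(\log\tau)''$ belong to the sequence. Then
$$\varphi(s):=e^{-s\tau'(x)/\tau(x)}\,\frac{\tau(x+s)}{\tau(x)}=\int e^{sy}\,d\pi(y)$$
for a finitely supported probability measure $\pi$ with mean zero. By Jensen's inequality, $\varphi(\pm h)\ge1$. Moreover
$$\log\varphi(h)+\log\varphi(-h)=\frac16\int_{-h}^h(h-|y|)V(x+y)\,dy\le B,$$
where $B\ge0$ is uniform along the sequence. Hence $|\varphi(s)|\le\varphi(h)+\varphi(-h)\le2e^B$ for complex $|s|\le h$. By the Schwarz lemma, $|\varphi-1|\le\frac12$ for $|s|\le he^{-B}/6$. So the functions $V(x+s)=6(\log\varphi)''(s)$ are holomorphic and uniformly bounded on a fixed smaller disc. Montel's theorem and a diagonal argument finish the proof.
\end{proof}

\begin{lemma}\label{lem:generate}
Let $V$ be given by \eqref{eq:multi}, where either all $c_i>0$, or $n=1$ and $-2\kappa_1<c_1<0$. Then $V$ is a uniform limit on $[0,\infty)$ of states $u(\cdot,T)$ of regular solutions starting from rest.
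\end{lemma}
\begin{proof}
Let $\Phi(y,t)=\sum_ic_ie^{-\kappa_iy+8\kappa_i^3(t-T)}$. In both cases there is $c>0$, independent of $T$, such that $\Q_{\Phi(\cdot,t)}(g)\ge c\|g\|^2$ on $L^2(\R^+)$ for all $t\le T$. Let $\varrho$ be smooth, equal to $1$ on $[0,\infty)$ and to $0$ on $(-\infty,-1]$. Define
\begin{equation}\label{eq:gen}
F(\cdot,t)=\Phi(\cdot,t)-e^{-8t\pd_y^3}\big[\varrho\,\Phi(\cdot,0)\big],\qquad0\le t\le T .
\end{equation}
Then $F_t+8F_{yyy}=0$, and $F(y,0)=0$ for $y\ge0$. The function $\varrho\,\Phi(\cdot,0)$ is $O(e^{-8\kappa_1^3T})$ in every Schwartz seminorm, and the Airy group grows at most polynomially on the Schwartz space. So the last term in \eqref{eq:gen} tends to zero in that space as $T\to\infty$, uniformly for $0\le t\le T$.

For large $T$, the kernels $F(\cdot,t)$ are therefore admissible on $[0,\infty)$. By (M1) and (M3), $u=-3q_F$ is a regular solution starting from rest. Finally $F(\cdot,T)\to\sum_ic_ie^{-\kappa_iy}$. The derivative of formula \eqref{eq:prim} in $x$ depends continuously on the kernel, uniformly for $x\ge0$. Together with (M2), this gives $u(\cdot,T)\to V$ uniformly.
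\end{proof}

\begin{remark}\label{rem:linear}
For the linear equation, \eqref{eq:gen} produces every real combination of the functions $e^{-\kappa x}$, $\kappa>0$, as a limit of states reached from rest. These combinations are dense in $L^2(\R^+)$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:lower}]
(a) Apply \eqref{eq:main1} with $d=x$, and let $\omega=C_N(1+x^3/t)^{-N}$. Then
$$u(x,t)\ge V(x)-\omega\frac{\sqrt{V(x)}}x-\frac\omega{x^2}\ge-\frac{\omega+\omega^2/4}{x^2}.$$

(b) Apply Lemma \ref{lem:generate} with $\tau=1-\vartheta e^{-2\kappa x}$, where $0<\vartheta<1$. As $\vartheta\to1$, the profile tends to $-6\kappa^2/\sinh^2(\kappa x)$. This tends to $-6x^{-2}$ as $\kappa\to0$. Both limits are locally uniform on $\R^+$.

(c) Write $U_n=u_n(\cdot,t_n)$. Since $U_n\ge-C_0'x^{-2}$ and $U_n$ converges in $\mathcal D'$, the sequence is bounded in $L^1_{\rm loc}(\R^+)$, and $U\ge-C_0'x^{-2}$. Let $V_n$ be given by Theorem \ref{thm:main} with $N=0$. By \eqref{eq:main1}, $V_n\le2|U_n|+Cd^{-2}$ on $[d,\infty)$. By Lemma \ref{lem:compact}, a subsequence of $V_n$ converges locally uniformly on $(d,\infty)$ to a soliton gas $V$. The two inequalities contained in \eqref{eq:main1} then pass to the limit in $\mathcal D'$. In particular $U$ is locally bounded.
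\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:far}]
Assume (i). Apply Theorem \ref{thm:main} to $u_n$ with $N=0$ and $d=x_n/2$, and let $V_n$ be the resulting profile translated to the left by $x_n$. By \eqref{eq:main2}, $u_n(x_n+\cdot,t_n)-V_n\to0$ in $\mathcal D'(I)$, so $V_n\to U$ in $\mathcal D'(I)$. Since $V_n\ge0$, the sequence is bounded in $L^1_{\rm loc}(I)$. By Lemma \ref{lem:compact}, $V_n\to U$ locally uniformly, and $U$ is nonnegative and real analytic. Now \eqref{eq:main1} shows that the convergence in (i) is locally uniform.

Conversely, let $V_n\to U$ locally uniformly on $I$, with $V_n$ multisoliton profiles. By Lemma \ref{lem:generate}, there are regular solutions $u_n$ starting from rest, and times $t_n$, such that $|u_n(x,t_n)-V_n(x-n)|\le1/n$ for $x\ge0$. Then (i) holds with $x_n=n$.
\end{proof}

\end{document}
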